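\documentclass{article}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{maintheorem}[theorem]{Main theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{keylemma}[theorem]{Key lemma}
\newtheorem{locality}[theorem]{Locality lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\numberwithin{equation}{section}

\newcommand{\parbf}[1]{\medskip\noindent\textbf{#1}}
\newcommand{\CAT}{\mathrm{CAT}}
\newcommand{\DD}{\mathbb{D}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\HH}{\check H}
\newcommand{\eps}{\varepsilon}
\newcommand{\len}[1]{\langle #1\rangle}
\newcommand{\intr}[1]{\langle|#1|\rangle}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\length}{length}
\DeclareMathOperator{\md}{md}
\DeclareMathOperator{\Lim}{Lim}

\begin{document}

\title{Saddle maps of any dimension\\ inherit upper curvature bounds}
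\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Call a continuous map from a compact metrizable space to a $\CAT(\kappa)$ space \emph{saddle} if the inverse images of small convex sets have trivial first \v Cech cohomology.
We prove that the intrinsic metric induced by a saddle map is $\CAT(\kappa)$.
There is no restriction on the sign of $\kappa$, or on the dimension and regularity of the two spaces.
This extends the theorem of Petrunin and Stadler on metric-minimizing discs.
\end{abstract}

\section{Introduction}

\parbf{Main result.}
Roughly speaking, a disc $s\colon\DD\to Y$ is metric-minimizing if its length metric cannot be decreased while its boundary stays fixed.
Anton Petrunin and Stephan Stadler \cite[Theorem 1.1]{PS} proved that such a disc in a $\CAT(0)$ space is itself $\CAT(0)$.
No convex set $C$ can cut a hat off a metric-minimizing disc, since the hat could be pressed into $C$.
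In other words, $s^{-1}(C)$ has no holes.
We show that this topological property alone implies the curvature bound, and that the disc can be replaced by an arbitrary compact metrizable space.

Let $\kappa\in\RR$ and let $Y$ be a complete length $\CAT(\kappa)$ space.
Set $\varpi=\pi/\sqrt\kappa$ if $\kappa>0$ and $\varpi=\infty$ otherwise.
A \emph{small convex set} is a closed convex subset of $Y$ that lies in a ball of radius less than $\varpi/2$.

Let $E$ be a metrizable space and $f\colon E\to Y$ a continuous map.
We always assume that $f$ is \emph{proper}, meaning that inverse images of closed balls are compact.
We call $f$ \emph{saddle} if
\[\HH^1(f^{-1}(C))=0\quad\text{for every small convex set } C\subset Y.\]
Here $\HH^1$ is \v Cech cohomology with integer coefficients.
So the condition says that every continuous map from $f^{-1}(C)$ to the circle is null-homotopic.

We pull back the metric as in \cite{PS}.
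The \emph{connecting pseudometric} $|x-x'|_f$ is the infimum of $\diam f(Q)$ over connected sets $Q\ni x,x'$.
The length pseudometric that it induces is called \emph{intrinsic} and denoted by $\intr{x-x'}_f$.
The associated metric spaces are $|E|_f$ and $\intr E_f$.
If the fibers of $f$ are totally disconnected, then $\intr{x-x'}_f$ is the usual length metric $\len{x-x'}_f$, the infimum of $\length(f\circ\gamma)$ over paths $\gamma$ from $x$ to $x'$.
These distances may be infinite; we call such a space $\CAT(\kappa)$ if all its metric components are.

\begin{maintheorem}\label{thm:main}
Let $\kappa\in\RR$ and let $f\colon E\to Y$ be a saddle map to a $\CAT(\kappa)$ space.
Then $\intr E_f$ is $\CAT(\kappa)$.
\end{maintheorem}

The space $E$ may be infinite-dimensional and need not be locally connected; the space $Y$ need not be locally compact.
Properness of $f$ is used in an essential way, and we do not know whether it can be dropped.
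For inclusions the theorem reads as follows.

\begin{corollary}\label{cor:sets}
Let $E$ be a compact subset of a $\CAT(\kappa)$ space, or a closed subset of a proper $\CAT(\kappa)$ space.
If $\HH^1(E\cap C)=0$ for every small convex set $C$, then the induced length metric on $E$ is $\CAT(\kappa)$.
\end{corollary}

For example, take three compact convex sets in a $\CAT(0)$ space.
Suppose that every closed convex set that meets their three pairwise intersections also meets their common intersection.
By the nerve theorem and the corollary, their union is $\CAT(0)$.
This is an analog of Reshetnyak's gluing theorem for three sets.

Here is what the theorem gives for discs.

\begin{corollary}\label{cor:discs}
Let $\kappa\in\RR$ and let $s\colon\DD\to Y$ be a continuous map to a $\CAT(\kappa)$ space.
Assume one of the following.
\begin{enumerate}
\item[(a)] For every small convex set $C$, each component of $\DD\setminus s^{-1}(C)$ meets $\partial\DD$.
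\item[(b)] The pseudometric $\intr{{*}-{*}}_s$ is minimal among those induced by continuous maps with the same boundary values.
\item[(c)] The map $s$ is a metric-minimizing disc in the sense of \cite{PS}.
\end{enumerate}
Then $\intr\DD_s$ is $\CAT(\kappa)$.
If $\length(s|_{\partial\DD})<2\varpi$, then $\intr\DD_s$ is a disc-retract whose boundary curve is the projection of $\partial\DD$.
\end{corollary}

In case (c) the length and intrinsic pseudometrics agree \cite[Proposition 3.1]{PS}, so for $\kappa=0$ we recover the main theorem of \cite{PS}.
Case (b) contains Conjecture 9.1 of \cite{PS}, without its compactness assumption.
Case (a) contains the theorem of Alexander Lytchak and Sophia Wagner on length-continuous length-minimizing discs in $\CAT(\kappa)$ spaces \cite[Theorem 1.1]{LW}; see \cite[Lemmas 4.2 and 4.4]{LW} and \cite[Proposition 9.3]{PS}.

For $Y=\RR^3$, case (a) is the conjecture of Samuel Shefel; see \cite[Chapter 4]{AKP}.
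He treated graphs and maps to the plane \cite{Sh1,Sh2}.
Dimitrios Kalikakis extended the result on graphs to three-dimensional spaces of constant curvature \cite{K1} and introduced saddle surfaces in metric spaces \cite{K2}.

Corollary~\ref{cor:sets} also has predecessors.
Stephanie Alexander, David Berg and Richard Bishop characterized upper curvature bounds for smooth domains \cite{ABB}.
For open sets in $\RR^3$, a condition on plane sections called two-convexity implies nonpositive curvature \cite[Chapter 4]{AKP}; in $\RR^4$ it does not \cite[Section 5]{PP}.
Russell Ricks \cite{R}, and Lytchak and Stadler \cite{LS}, proved curvature bounds for subsets with trivial first homology in two-dimensional spaces.
For proper spaces, the \v Cech version of these results follows at once from Corollary~\ref{cor:sets}.
Indeed, all closed sets in a contractible two-dimensional space have trivial $\HH^2$.
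So by the Mayer--Vietoris sequence, $\HH^1(E)=0$ implies $\HH^1(E\cap C)=0$.

In nonpositive curvature, the saddle condition can be checked locally.

\begin{proposition}\label{prop:local}
Let $E$ be compact, $\HH^1(E)=0$, and let $f\colon E\to Y$ be a continuous map to a $\CAT(0)$ space.
Suppose there is $\eta>0$ such that $\HH^1(f^{-1}(C))=0$ for all closed convex sets $C$ of diameter at most $\eta$.
Then $f$ is saddle.
\end{proposition}

\parbf{Structure of the paper.}
Section~\ref{sec:defs} contains preliminaries.
In Section~\ref{sec:local} we extend the saddle condition from convex sets to sublevel sets of locally convex functions.

In Section~\ref{sec:key} we glue the balls of radius $r$ around the points $f(x)$ into a many-sheeted neighborhood of $f$, called a tube.
The key lemma says that the distance functions of the tube satisfy comparison within each ball.
This is where the saddle condition is used.

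A geodesic of the tube may run along its boundary without staying in any one ball.
In Section~\ref{sec:geod} we control its bending by a finite measure.
In Section~\ref{sec:curv} we show that the bending does not spoil the comparison.
This step needs more than convexity of the ambient metric; by a result of Dmitri Burago and Sergei Ivanov \cite{BI}, saddle surfaces in normed spaces may be positively curved.

In Section~\ref{sec:proof} we let $r\to0$ and reduce the case $\kappa>0$ to $\kappa=0$ by passing to cones.
Section~\ref{sec:discs} treats discs.

\section{Definitions}\label{sec:defs}

We use the standard facts on $\CAT(\kappa)$ spaces from \cite{BH}.
We also use Reshetnyak's majorization theorem \cite{Re}: a closed curve of length less than $2\varpi$ is the length-preserving image of the boundary of a convex figure in the model plane, under a short map of that figure.
As usual, \emph{short} means $1$-Lipschitz.

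\parbf{Cohomology.}
\v Cech cohomology of compact spaces has a Mayer--Vietoris sequence, and it is \emph{continuous}: the cohomology of a nested intersection is the direct limit \cite[Chapter 6]{Sp}.
A component of a compact space is the intersection of its open-and-closed neighborhoods.
It follows that
\begin{equation}\label{eq:components}
\HH^1(A)=0\quad\iff\quad\HH^1(Q)=0\ \text{ for every component $Q$ of $A$}.
\end{equation}
In particular, if $E$ is compact, the restriction of a saddle map to a component of $E$ is saddle.

The next lemma is a form of the classical arguments of Janiszewski and Helly.

\begin{lemma}\label{lem:helly}
Let $U_t$, $t\in[t_0,t_1]$, be subsets of a compact metrizable space such that $\{(t,x):x\in U_t\}$ is closed and $\{t:x\in U_t\}$ is convex for each $x$.
Assume $\HH^1(\bigcup_tU_t)=0$.
If two points lie in one component of $U^-=\bigcup_{t\le\tau}U_t$ and in one component of $U^+=\bigcup_{t\ge\tau}U_t$, then they lie in one component of $U_\tau$.
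\end{lemma}

\begin{proof}
The sets $U^\pm$ are compact and $U^-\cap U^+=U_\tau$.
By the Mayer--Vietoris sequence, each locally constant integer function on $U_\tau$ is a difference of restrictions of such functions on $U^-$ and $U^+$.
So it takes equal values at the two points.
\end{proof}

\parbf{Limits.}
Fix a nonprincipal ultrafilter $\omega$.
For bounded sequences of numbers and for sequences in compact metrizable spaces, $\Lim$ denotes the $\omega$-limit.
If $Q_n$ are continua in such a space, then $\Lim Q_n=\{\Lim x_n:x_n\in Q_n\}$ is a continuum.

For $\kappa\le0$ we also use the ultralimit+projection construction of \cite{PS}.
Given a bounded sequence $y_n\in Y$, let $\Lim y_n$ be the point of $Y$ nearest to its ultralimit in $Y^\omega$.
This agrees with the $\omega$-limit in $Y$ whenever the latter exists, and
\begin{equation}\label{eq:lim}
|\Lim y_n-\Lim z_n|\le\Lim|y_n-z_n|.
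\end{equation}
Limits in products are taken coordinatewise.
A function $w$ will be called \emph{semicontinuous} if $w(\Lim v_n)\le\Lim w(v_n)$ for each bounded sequence whose limit lies in the domain of $w$.
This implies ordinary lower semicontinuity.

\parbf{Intrinsic pseudometric.}

\begin{lemma}\label{lem:intrinsic}
Let $f\colon E\to Y$ be continuous and proper.
\begin{enumerate}
\item[(a)] The inverse image in $E$ of a path in $|E|_f$ is a continuum.
The length of the path equals the length of its image in $Y$.
\item[(b)] The intrinsic pseudometric is lower semicontinuous on $E\times E$.
The space $\intr E_f$ is complete, and any two points at finite distance are joined by a geodesic.
\end{enumerate}
\end{lemma}

\begin{proof}
Passing to limits of continua, we see that the infimum defining $|x-x'|_f$ is attained when finite, and that $|x-x'|_f$ is lower semicontinuous.
In particular, the points of $|E|_f$ are the components of the fibers of $f$.

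Let $\gamma$ be a path in $|E|_f$.
The set $\{(t,x):|x-\gamma(t)|_f=0\}$ is compact and has connected fibers over $[0,1]$; so it is a continuum.
Applying this to subarcs gives $|\gamma(t)-\gamma(t')|_f\le\diam f(\gamma[t,t'])$, and (a) follows.

Let $\gamma_n\colon[0,1]\to E$ be $L_n$-Lipschitz for the connecting pseudometric, with bounded $L_n$ and convergent ends.
Then $\Lim\gamma_n$ is $(\Lim L_n)$-Lipschitz.
This gives lower semicontinuity and the existence of geodesics.
A Cauchy sequence in $\intr E_f$ has a partial limit in $E$, and by lower semicontinuity it converges to this point in $\intr E_f$.
\end{proof}

Part (a) yields a \emph{restriction principle}.
Suppose a closed set $E'\subset E$ contains the inverse image of a rectifiable curve in $\intr E_f$.
Then this is also a curve of the same length in $\intr{E'}_f$.
Since the map $\intr{E'}_f\to\intr E_f$ is short, a geodesic triangle whose inverse image lies in $E'$ remains a geodesic triangle in $\intr{E'}_f$.
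If it is thin there, it is thin in $\intr E_f$.

\parbf{Distance-like functions.}
Assume $\kappa\le0$.
Let $\md$ be the solution of $h''+\kappa h=1$ with $h(0)=h'(0)=0$.
A function $\ell$ on a geodesic is a \emph{model function} if it becomes the distance to a point once the geodesic is identified with a segment in the model plane of curvature $\kappa$.
Then $\md\ell$ solves the same equation in the arclength parameter.

A function $u$ on a convex set is \emph{distance-like} if on every geodesic it lies below a model function with the same end values.
In this case
\begin{equation}\label{eq:comparison}
(\md u)''+\kappa\cdot\md u\ge1
\end{equation}
and $(u^2)''\ge2$ along unit-speed geodesics, in the sense of distributions.
A geodesic space satisfies the $\CAT(\kappa)$ comparison if and only if the distance to each point satisfies \eqref{eq:comparison}.

\begin{lemma}\label{lem:rails}
Assume $\kappa\le0$.
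Let $u$ be distance-like on a convex set $K\subset Y$, and let $\ell$ be a model function on a geodesic $q_t$, $t\in[0,1]$, in $Y$.
\begin{enumerate}
\item[(a)] Both projections of
$W=\{(t,z)\in[0,1]\times K:u(z)+|z-q_t|\le\ell(t)\}$
are convex.
\item[(b)] Set $H(z)=\max\{0,\max_t(\ell(t)-|z-q_t|)\}$.
Then $\max\{0,\md u-\md H\}$ is convex on $K$.
\end{enumerate}
\end{lemma}

\begin{proof}
(a) Let $(t_0,z_0),(t_1,z_1)\in W$ with $t_0\le t_1$.
Let $m\ge u$ be the model function on $[z_0z_1]$ with the same end values.
Glue the corresponding model triangle to $Y$ along $[z_0z_1]$.
By Reshetnyak's gluing theorem the result is $\CAT(\kappa)$.
The distance from the apex to $q_t$ is $\min_{z\in[z_0z_1]}(m(z)+|z-q_t|)$.
It is at most $\ell(t)$ at $t_0$ and $t_1$, and hence in between.
Thus the compact set
\[\{(t,z)\in[t_0,t_1]\times[z_0z_1]:m(z)+|z-q_t|\le\ell(t)\}\subset W\]
has nonempty convex fibers over $[t_0,t_1]$, so it is connected.
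It contains $(t_0,z_0)$ and $(t_1,z_1)$, so it projects onto both factors.

(b) The function $H$ is short.
Consider a geodesic such that the end values of $H$ are positive and their sum exceeds its length.
Applying (a) to the model function $m$ with these end values, in place of $u$, we get $H\ge m$ on this geodesic.
So along any unit-speed geodesic, $h=\md H$ satisfies $h''+\kappa h\le1$ wherever $H>0$.
If $H$ vanishes at time $t_0$, then $\md|t-t_0|$ is an upper barrier for $h$.
Hence the inequality holds everywhere.
It follows that $w=\md u-\md H$ satisfies $w''\ge-\kappa w$.
So $w$ is convex wherever it is positive, and (b) follows.
\end{proof}

\section{Locality lemma}\label{sec:local}

In Sections \ref{sec:local}--\ref{sec:curv} we assume that $\kappa\le0$ and $E$ is compact.
The saddle condition then applies to all closed convex sets, including $Y$.

A continuum $Q\subset E$ is \emph{$\eta$-small} if $\diam f(Q)\le\eta$.
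A bounded lower semicontinuous function $G\colon E\to\RR$ is \emph{$\eta$-convex} if on each $\eta$-small continuum it agrees with $g\circ f$ for some lower semicontinuous convex function $g\colon Y\to(-\infty,\infty]$.
The function $g$ may depend on the continuum.

\begin{locality}\label{lem:local}
Assume $\HH^1(E)=0$ and $\HH^1(f^{-1}(C))=0$ for all closed convex sets $C$ of diameter at most $\eta$.
Then $\HH^1(\{G\le0\})=0$ for every $\eta$-convex function $G$.
\end{locality}

Proposition~\ref{prop:local} is the case $G(x)=\dist(f(x),C)$.
In the proof we cut off small caps from $E$ until only $\{G\le0\}$ remains.

\begin{proof}
Set $A_0=\{G\le0\}$ and suppose $0\ne\xi\in\HH^1(A_0)$.
Let $\mathcal A$ be the family of compact sets $A\supset A_0$ with the following property: for each $\eta$-small continuum $Q$ there is a closed convex set $C$ such that $A\cap Q=f^{-1}(C)\cap Q$.
This family contains $E$ and is closed under intersections.
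The class $\xi$ does not extend to $E$.
By continuity and Zorn's lemma, there is a minimal set $A\in\mathcal A$ to which $\xi$ does not extend.
Since $A\ne A_0$, we have $\eps=\frac14\sup_AG>0$.

Let $\bar G$ be the least upper semicontinuous function on $f(A)$ such that $\bar G\circ f\ge G$ on $A$.
For a continuous function $\beta$, denote by $M(\beta)$ the set of maximum points of $\bar G+\beta$.
As $\delta\to0^+$, the sets $M(\beta+\delta|q-{*}|)$ accumulate only at those points of $M(\beta)$ that are farthest from $q$.
Take an $\frac\eta8$-net $q_1,\dots,q_n$ in $f(A)$ and choose small $\delta_1,\dots,\delta_n>0$ one after another.
We obtain a convex function $\beta=\sum\delta_i|q_i-{*}|$ such that $0\le\beta\le\eps$ on $f(A)$ and each $|q_i-{*}|$ varies by less than $\frac\eta8$ on $M(\beta)$.
It follows that $\diam M(\beta)\le\frac38\eta$.

For $0<\tau<\eps$, set
\[A'=\{x\in A:G(x)+\beta(f(x))\le\sup\nolimits_A(G+\beta\circ f)-\tau\}.\]
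Then $A'\in\mathcal A$ and $A'\ne A$; so $\xi$ extends to $A'$.
If $\tau$ is small, then $f(A\setminus A')$ lies in a closed ball $B$ of radius $\frac\eta2$.
Set $A''=A\cap f^{-1}(B)$, so that $A=A'\cup A''$.

Each component $Q$ of $f^{-1}(B)$ is $\eta$-small; so $A'\cap Q=f^{-1}(C)\cap Q$ for a closed convex set $C$.
Therefore each component of $A'\cap A''$ is a component of some set $f^{-1}(C\cap B)$.
By \eqref{eq:components}, $\HH^1(A'\cap A'')=0$.
By the Mayer--Vietoris sequence, $\xi$ extends to $A$, a contradiction.
\end{proof}

\section{Key lemma}\label{sec:key}

In Sections \ref{sec:key}--\ref{sec:curv} we assume in addition that $E$ is connected and $f$ is saddle.

\parbf{Tubes.}
Fix a function $\psi(y)=\delta|y-q|+c$ on $Y$, where $0\le\delta\le\frac12$.
The main case is $\psi=0$; other choices appear only in the proof of Lemma~\ref{lem:first}.
Set $r_0=\max\psi\circ f$ and
\[\phi_x(y)=|f(x)-y|+\psi(y).\]
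For $r\ge r_0$, define the \emph{tube}
\[T_r=\{(x,y)\in E\times Y:\phi_x(y)\le r\}.\]
We write its points as $a=(x_a,y_a)$ and call $x_a$ the \emph{label} of $a$.
The points with label $x$ form a \emph{piece}.
We identify it with the bounded closed convex set $\{\phi_x\le r\}$, which contains $f(x)$.
By \eqref{eq:lim}, if $a_n\in T_{r_n}$, then $\Lim a_n\in T_{\Lim r_n}$.

Points $(x,y)$ and $(x',y)$ are \emph{equivalent} in $T_r$ if $x$ and $x'$ lie in a continuum $Q$ such that $Q\times\{y\}\subset T_r$.
A \emph{chain} in $T_r$ is a finite sequence in which consecutive points are equivalent or have the same label.
Its length is the sum of the distances between the consecutive $Y$-coordinates.
Its \emph{trace} is the union of its labels and of the continua that provide the equivalences.
The trace is a continuum, and each of its points is the label of a point equivalent to a member of the chain.

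Let $\tilde d_r(a,b)\in[0,\infty]$ be the infimum of the lengths of chains from $a$ to $b$ in $T_r$.
It is nonincreasing in $r$.
We equip $T_r$ with the pseudometric
\[d_r(a,b)=\sup_{R>r}\tilde d_R(a,b).\]

A family of functions $u_r\colon T_r\times T_r\to\RR$, $r>r_0$, is \emph{admissible} if
\begin{enumerate}
\item[(i)] $u_r(a,a)=0$ and $u_r(a,b)\ge|y_a-y_b|$; moreover, $u_r$ is nonincreasing in $r$ and uniformly bounded for bounded $r$;
\item[(ii)] $u_r(a,{*})$ is short on each piece and takes equal values at equivalent points;
\item[(iii)] $u_r(a,b)$ is semicontinuous in $(r,a,b)$;
\item[(iv)] for fixed labels, $u_r(a,b)$ is convex in $(r,y_a,y_b)$;
\item[(v)] $u_r(a,{*})$ is distance-like on each piece.
\end{enumerate}

\begin{keylemma}\label{lem:key}
The family $d_r$, $r>r_0$, is the limit of an increasing sequence of admissible families $u^k_r$.
In particular, it satisfies (iii) and (iv), and it satisfies (v) wherever it is finite.
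\end{keylemma}

First we translate the locality lemma to tubes.

\begin{lemma}\label{lem:holes}
Let $r_t>r_0$ be an affine function of $t\in[0,1]$.
Let $w_\eta(t,v)$ be defined for $\eta,t\in[0,1]$ and $v\in T_{r_t+\eta}$.
Assume that it is bounded, semicontinuous in $(\eta,t,v)$, nonincreasing in $\eta$, and convex in $(t,y_v)$ for fixed $\eta$ and $x_v$.
Assume also that it takes equal values at points equivalent in $T_{r_t+\eta}$.
Then
\[U=\{x_v:w_0(t,v)\le0\text{ for some }t\}\]
is compact and $\HH^1(U)=0$.
\end{lemma}

\begin{proof}
For $\eta>0$, set
\[G_\eta(x)=\min\{w_\eta(t,(x,z)):t\in[0,1],\ \phi_x(z)\le r_t\}.\]
By semicontinuity, the minimum is attained, $G_\eta$ is lower semicontinuous, and $U$ is the nested intersection of the sets $\{G_\eta\le0\}$.

Let $Q$ be an $\eta$-small continuum and $x_0,x\in Q$.
If $\phi_x(z)\le r_t$, then $(x,z)$ and $(x_0,z)$ are equivalent in $T_{r_t+\eta}$.
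So $G_\eta=g\circ f$ on $Q$, where
\[g(y)=\inf\{w_\eta(t,(x_0,z)):t\in[0,1],\ |y-z|+\psi(z)\le r_t\}\]
if $|y-f(x_0)|\le\eta$, and $g(y)=\infty$ otherwise.
The function $g$ is convex and lower semicontinuous.
Thus $G_\eta$ is $\eta$-convex, and it remains to apply the locality lemma and continuity.
\end{proof}

\begin{proof}[Proof of the key lemma]
The family $u^0_r(a,b)=|y_a-y_b|$ is admissible.
Given an admissible family $u$, consider the compact sets
\[U(r,a,b,c)=\{x_v:v\in T_r,\ u_r(a,v)+|y_v-y_b|\le c\}.\]
Let $u^+_r(a,b)$ be the least $c$ such that $x_a$ and $x_b$ lie in one component of $U(r,a,b,c)$.
Let us show that $u^+\ge u$ and $u^+$ is admissible.

For large $c$ we have $U=E$; so $u^+$ is bounded for bounded $r$.
By (iii) and \eqref{eq:lim}, a limit of continua in $U(r_n,a_n,b_n,c_n)$ lies in the set $U$ with the limit parameters.
Hence the least $c$ exists and $u^+$ satisfies (iii).
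By (ii), $x_b\in U$ if and only if $c\ge u_r(a,b)$.
In this case $U$ also contains each continuum that provides an equivalence between $b$ and another point.
This gives $u^+\ge u$ and the second part of (ii).
The rest of (i) and (ii) follows directly from the definition.

\emph{Property (iv).}
Let $r_t$ be affine, and let $a_t,b_t\in T_{r_t}$ move along geodesics of $Y$ with fixed labels $x_a,x_b$.
Let $c_t$ be the affine function that agrees with $u^+_{r_t}(a_t,b_t)$ at $t=0$ and $t=1$.
Set $U_t=U(r_t,a_t,b_t,c_t)$.
By (iii) the set $\{(t,x):x\in U_t\}$ is closed, and by (iv) each set $\{t:x\in U_t\}$ is convex.
Lemma~\ref{lem:holes}, applied to
\[w_\eta(t,v)=u_{r_t+\eta}(a_t,v)+|y_v-y_{b_t}|-c_t,\]
gives $\HH^1(\bigcup U_t)=0$.
The points $x_a,x_b$ lie in one component of $U_0$ and in one component of $U_1$.
By Lemma~\ref{lem:helly} they lie in one component of each $U_t$; that is, $u^+_{r_t}(a_t,b_t)\le c_t$.

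\emph{Property (v).}
Fix $r$ and $a$, and let $b_t$ be a geodesic in a piece.
By (i) and (ii) for $u^+$, there is a model function $\ell$ with end values $u^+_r(a,b_0)$ and $u^+_r(a,b_1)$.
Set $U_t=U(r,a,b_t,\ell(t))$.
By Lemma~\ref{lem:rails}(a), each set $\{t:x\in U_t\}$ is convex.
With $H$ as in Lemma~\ref{lem:rails}(b), we have
\[\bigcup U_t=\{x_v:v\in T_r,\ u_r(a,v)\le H(y_v)\}.\]
(If $u_r(a,v)=0$, then $y_v=y_a$, and so $x_v\in U_0$.)
Lemma~\ref{lem:holes}, applied to
\[w_\eta(v)=\max\{0,\md u_{r+\eta}(a,v)-\md H(y_v)\},\]
gives $\HH^1(\bigcup U_t)=0$.
As before, $u^+_r(a,b_t)\le\ell(t)$.

\emph{The limit.}
Set $u^{k+1}=(u^k)^+$ and $u=\sup_ku^k$.
By (i) and (ii), $u^k_R\le\tilde d_R$.
Letting $R\to r^+$ and using (iii), we get $u_r\le d_r$.

Conversely, fix $R>r$ and assume $u_r(a,b)<\infty$.
Passing to the limit of the continua that define $u^{k+1}_r(a,b)$, we obtain a continuum $Q\ni x_a,x_b$ such that each $x\in Q$ is the label of a point $v\in T_r$ with
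\begin{equation}\label{eq:descent}
u_r(a,v)+|y_v-y_b|\le u_r(a,b).
\end{equation}
If $\phi_x(y_b)\le R$ for all $x\in Q$, then $\tilde d_R(a,b)\le|y_a-y_b|\le u_r(a,b)$.
Otherwise $\{x\in Q:\phi_x(y_b)\le R\}$ is a proper closed subset of the continuum $Q$.
So the component of $x_b$ in this subset reaches its boundary; that is, it contains a point $x$ with $\phi_x(y_b)=R$.
The corresponding point $v$ satisfies
\[\tilde d_R(v,b)\le|y_v-y_b|\qquad\text{and}\qquad|y_v-y_b|\ge\tfrac12(R-r).\]
Repeat the argument with $v$ in place of $b$.
By \eqref{eq:descent}, the process stops after finitely many steps and gives $\tilde d_R(a,b)\le u_r(a,b)$.
Hence $d_r\le u_r$.
\end{proof}

\section{Geodesics in tubes}\label{sec:geod}

From now on $T_r$ and $d_r$ refer to $\psi=0$; in the general case we write $T^\psi_r$ and $d^\psi_r$.
We identify $T_0$, the graph of $f$, with $E$.
Curves in $T_r$ are continuous with respect to $d_r$; their labels need not vary continuously.

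\begin{lemma}\label{lem:sheets}
\leavevmode
\begin{enumerate}
\item[(a)] If $d_r(a,b)\le h$, then $x_a$ and $x_b$ lie in a continuum on which $|f-y_a|\le r+h$.
In particular, $(x_a,q)$ and $(x_b,q)$ are equivalent in $T_R$ whenever $R\ge r+h+|q-y_a|$.
\item[(b)] Let $\gamma=(x,y)$ be a curve in $T_r$, and let $y^*$ be a curve in $Y$ such that
\[r+|y(t)-y^*(t)|+\psi(y^*(t))<R\]
for all $t$.
Set $\gamma^*=(x,y^*)$.
Then for every $t_0$ and all $t$ close to $t_0$, the point $\gamma^*(t)$ is equivalent in $T^\psi_R$ to $(x(t_0),y^*(t))$.
\end{enumerate}
\end{lemma}

\begin{proof}
For (a), take the limit of the traces of chains from $a$ to $b$ in $T_{r+1/n}$ of length at most $h+\frac1n$.
For (b), use the continuum that (a) provides for $\gamma(t_0)$ and $\gamma(t)$.
\end{proof}

Thus, up to equivalence, $\gamma^*$ runs locally in one piece.
In particular, the $d^\psi_R$-distance between its ends is at most $\length y^*$.
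If $y^*$ is a geodesic, then the convexity properties from the key lemma hold along $\gamma^*$.

\begin{lemma}\label{lem:zero}
\leavevmode
\begin{enumerate}
\item[(a)] For $r\ge0$, any two points of $T_r$ at finite distance are joined by a geodesic.
\item[(b)] $d_0$ is the intrinsic pseudometric induced by $f$.
\item[(c)] For $p\in E$ and $n>0$, the set $E_n=\{x:d_0(p,x)\le n\}$ is a continuum, $f|_{E_n}$ is saddle, and $\diam\intr{E_n}_f\le2n$.
\end{enumerate}
\end{lemma}

\begin{proof}
(a) Chains give $L_n$-Lipschitz paths $\gamma_n\colon[0,1]\to T_{r+1/n}$ from $a$ to $b$ with $L_n\to d_r(a,b)$.
By semicontinuity, $\Lim\gamma_n$ is $d_r(a,b)$-Lipschitz with respect to $d_R$ for each $R>r$, and so with respect to $d_r$.

(b) If $|x-x'|_f\le R$, then $\tilde d_R(x,x')\le|f(x)-f(x')|$.
Hence $d_0\le\intr{{*}-{*}}_f$.
The trace of a chain of length $L$ in $T_R$ has an image of diameter at most $L+2R$.
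Hence $d_0\ge|{*}-{*}|_f$, and by (a), $d_0\ge\intr{{*}-{*}}_f$.

(c) The ball $E_n$ contains the geodesics from $p$ to its points.
So the first and last statements follow from Lemma~\ref{lem:intrinsic} and the restriction principle.
For a nonempty closed convex set $C$, the function
\[G_k(x)=\max\{\,u^k_{1/k}(p,x)-n,\ \dist(f(x),C)\,\}\]
is $\frac1k$-convex.
The set $E_n\cap f^{-1}(C)$ is the nested intersection of the sets $\{G_k\le0\}$.
It remains to apply the locality lemma and continuity.
\end{proof}

Part (c) will allow us to reduce the main theorem to the case
\[D=\diam\intr E_f<\infty.\]
We assume this until the end of Section~\ref{sec:curv}.
Then $d_r\le D+2r$.
Fix $r>0$ and set $P=2D/r+4$.

\begin{lemma}\label{lem:radius}
If $R\ge r$, $h\ge0$ and $a,b\in T_R$, then $d_R(a,b)\le d_{R+h}(a,b)+Ph$.
\end{lemma}

\begin{proof}
Set $\theta=h/(h+R/2)$.
Move $a$ and $b$ toward the centers of their pieces by the fraction $\theta$; denote the resulting points by $a'$ and $b'$.
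Convexity (iv), between the radii $R+h$ and $R/2$, gives $d_R(a',b')\le d_{R+h}(a,b)+\theta D$.
Each point has moved by at most $\theta R$, and $\theta\le2h/R$.
\end{proof}

A \emph{lens} is a nonempty intersection of two closed balls in $(T_r,d_r)$.

\begin{lemma}\label{lem:lens}
The labels of the points of a lens form a continuum.
\end{lemma}

\begin{proof}
Let the balls have centers $a,b$ and radii $\alpha,\beta$.
For $t\in[-\alpha,\beta]$, set
\[U_t=\{x_v:v\in T_r,\ d_r(a,v)\le\alpha+t,\ d_r(b,v)\le\beta-t\}.\]
These sets satisfy the assumptions of Lemma~\ref{lem:helly}.
This follows from the key lemma and from Lemma~\ref{lem:holes}, applied to $d_{r+\eta}(a,v)+d_{r+\eta}(b,v)-\alpha-\beta$.

Let $v$ be a point of the lens.
Join it to $a$ by a chain in $T_{r+1/n}$ of length at most $\alpha+\frac1n$.
A point reached after length $\tau$ along this chain lies within $d_{r+1/n}$-distance $\alpha+\frac1n-\tau$ of $a$ and $\beta+\tau$ of $b$.
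So the limit of the traces joins $x_v$ to $x_a$ in $\bigcup_{t\le0}U_t$.
Similarly, $x_v$ and $x_b$ lie in one component of $\bigcup_{t\ge0}U_t$.
By Lemma~\ref{lem:helly}, $U_0$ is connected.
\end{proof}

The measure in the next lemma can be thought of as the force with which a geodesic presses against the boundary of the tube.

\begin{lemma}\label{lem:force}
For each unit-speed geodesic $\gamma=(x,y)\colon[0,L]\to T_r$ there is a finite measure $\mu$ on $[0,L]$ with the following property.
Let $J=(t_1,t_2)\subset[0,L]$, and let $y^*\colon[t_1,t_2]\to Y$ be the \emph{chord}, that is, the constant-speed geodesic from $y(t_1)$ to $y(t_2)$.
Then for all $h\ge0$ and $t\in J$,
\begin{align}
d_{r+h}(\gamma(t_1),\gamma(t_2))&\ge|J|-h\cdot\mu(J),\label{eq:force}\\
|y(t)-y^*(t)|&\le\tfrac12|J|\cdot\mu(J),\label{eq:chord}\\
\length y^*&\ge|J|\cdot(1-\tfrac12\mu(J)^2).\label{eq:speed}
\end{align}
\end{lemma}

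\begin{proof}
By convexity in the radius, the quotient
\[\tfrac1h\bigl(t_2-t_1-d_{r+h}(\gamma(t_1),\gamma(t_2))\bigr)\]
increases to a limit $F(t_1,t_2)\in[0,P]$ as $h\to0^+$.
By the triangle inequality, $F(t_1,t_2)\le F(0,t_2)-F(0,t_1)$.
Let $\mu$ be the derivative of the nondecreasing function $F(0,{*})$.
Then $F(t_1',t_2')\le\mu(J)$ for $[t_1',t_2']\subset J$, and \eqref{eq:force} follows by continuity.

Set $\sigma=\max|y-y^*|$ and $l^*=\length y^*$.
By Lemma~\ref{lem:sheets}(b) and \eqref{eq:force}, $|J|-l^*\le\sigma\mu(J)$.
Since $y$ is short, the $\CAT(0)$ comparison gives
\[\sigma^2\le\tfrac14\bigl(|J|^2-(l^*)^2\bigr)\le\tfrac12|J|\cdot(|J|-l^*).\]
These two inequalities imply \eqref{eq:chord} and \eqref{eq:speed}.
\end{proof}

\section{Curvature of tubes}\label{sec:curv}

\begin{theorem}\label{thm:tube}
Assume $\kappa\le0$, $E$ is a continuum, $f$ is saddle, and $\intr E_f$ has finite diameter.
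Then $(T_r,d_r)$ satisfies the $\CAT(\kappa)$ comparison for every $r>0$.
\end{theorem}

Fix $p\in T_r$ and a unit-speed geodesic $\gamma=(x,y)$ with its measure $\mu$.
Set $\rho_R=d_R(p,{*})$ and $\rho=\rho_r$.
We need to show that the distribution
\[\nu=(\md\rho\circ\gamma)''+\kappa\cdot\md\rho\circ\gamma-1\]
is nonnegative.
We show in turn that $\nu$ is a measure, that it has no negative atoms, and that it has no negative part.

For $\Theta\ge0$ and $R\ge r$, define on $T_R$ the function
\[\rho^\Theta_R=\inf_{h\ge0}(\rho_{R+h}+\Theta h).\]
It is short and convex on pieces and takes equal values at equivalent points.
By Lemma~\ref{lem:radius}, $\rho^P_r=\rho$ and $0\le\rho^\Theta_r-\rho^\Theta_R\le P(R-r)$ on $T_r$.

For $z\in T_r$, set
\[\Theta(z)=\sup_{h>0}\tfrac1h(\rho(z)-\rho_{r+h}(z))\in[0,P].\]
Thus $\rho^\Theta_r(z)=\rho(z)$ for $\Theta\ge\Theta(z)$.
Further,
\begin{equation}\label{eq:theta}
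\rho_{r+h}(v)+\Theta(z)h\le\rho(v)+o(h)\qquad\text{as $h\to0^+$ and $d_r(v,z)\to0$}.
\end{equation}
Indeed, given $\eps>0$, choose $h_0$ for which the quotient at $z$ exceeds $\Theta(z)-\eps$.
The same holds at all $v$ near $z$, and then, by convexity, for all $h\le h_0$.

\begin{lemma}\label{lem:measure}
For each $\Theta\ge0$, the distribution $(\rho^\Theta_r\circ\gamma)''$ is a locally finite signed measure.
In particular, so is $\nu$.
\end{lemma}

\begin{proof}
Set $u=\rho^\Theta_r\circ\gamma$ and $J=(t-h,t+h)$, and take $R>r+h\mu(J)$.
By \eqref{eq:chord} and Lemma~\ref{lem:sheets}(b), $\rho^\Theta_R$ is convex along the curve $\gamma^*$ given by the chord over $J$.
Therefore
\[u(t)-(P+1)(R-r)\le\rho^\Theta_R(\gamma^*(t))\le\tfrac12(u(t-h)+u(t+h)).\]
Let $R\to r+h\mu(J)$, divide by $h^2$, and let $h\to0$.
We get $u''\ge-4(P+1)\mu$.
\end{proof}

\parbf{Atoms.}
These are ruled out by a first variation inequality.

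\begin{lemma}\label{lem:first}
Let $z\in T_r$ with $\rho(z)>0$, and let $\zeta$ be a unit-speed geodesic from $z$ to $p$.
For $v\in T_r$, set $h=d_r(z,v)$ and $\Delta=\rho(v)-\rho(z)$.
Then, as $h\to0$,
\[d_r(v,\zeta(t))^2\le h^2+2t\Delta+t^2+o(h^2)\qquad\text{for }0\le t\le h.\]
\end{lemma}

\begin{proof}
Fix $0<\delta\le\frac12$ such that $\delta\cdot(r+\diam f(E))<r$.
Set $M=100/\delta^2$ and $\lambda=Mh$; we assume that $h>0$ is small.
On a geodesic from $v$ to $p$, take the point $b$ with $\rho(b)=\rho(z)-\lambda$; so $d_r(v,b)=\lambda+\Delta$.
Both $b$ and $\zeta(\lambda)$ lie in the lens
\[L=\{w\in T_r:d_r(z,w)\le\lambda+2h,\ \rho(w)\le\rho(z)-\lambda\}.\]

\emph{The lens is narrow in $Y$.}
The function
\[g(q)=\rho_{r+4\lambda}(x_z,q)+4\lambda\cdot\Theta(z)\]
is short and convex on the ball $|q-y_z|\le2\lambda$, and $g(y_z)\ge\rho(z)$.
By Lemma~\ref{lem:sheets}(a) and \eqref{eq:theta}, $g(y_w)\le g(y_z)-\lambda+o(h)$ for $w\in L$.
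So for $w,w'\in L$, the midpoint of $[y_wy_{w'}]$ is at distance at least $\lambda-o(h)$ from $y_z$.
By comparison,
\[|y_w-y_{w'}|^2\le4(\lambda+2h)^2-4(\lambda-o(h))^2\le25Mh^2.\]
Taking also $w=w'=b$, we obtain
\begin{equation}\label{eq:narrow}
|y_w-y_{w'}|\le\tfrac12\delta\lambda\qquad\text{and}\qquad\lambda':=|y_z-y_b|\ge\lambda-o(h).
\end{equation}

\emph{Tilting the tube.}
Let $y^*\colon[0,\lambda]\to Y$ be the constant-speed geodesic from $y_z$ to $y_b$.
The measure of $(0,\lambda)$ associated with $\zeta$ tends to $0$.
So \eqref{eq:chord} and \eqref{eq:narrow} give
\begin{equation}\label{eq:rail}
|y_{\zeta(t)}-y^*(t)|\le\tfrac12\delta t+o(h).
\end{equation}
Set
\[\psi(q)=\delta\cdot(|q-y_b|-\lambda')\qquad\text{and}\qquad R=r+2\delta h.\]
Note that $|\psi(q)|\le\delta|q-y_z|$.
In particular, $\max\psi\circ f<r$, so the key lemma applies to $T^\psi_R$.

Along geodesics of $T_r$ from $v$ to $z$ and from $v$ to $b$ we have $\psi<2\delta h$.
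By Lemma~\ref{lem:sheets}(b),
\[d^\psi_R(v,z)\le h\qquad\text{and}\qquad d^\psi_R(v,b)\le\lambda+\Delta.\]
Since $\psi(y^*(t))\le-\frac12\delta t$, the same lemma and \eqref{eq:rail} show that $\zeta^*(t)=(x_{\zeta(t)},y^*(t))$ runs locally in one piece of $T^\psi_R$.
It starts at $z$.
Its end is equivalent to $b$: the labels of $L$ form a continuum, and for each such label $x$ we have
\[|f(x)-y_b|+\psi(y_b)\le r+\tfrac12\delta\lambda-\delta\lambda'\le R.\]
Apply the key lemma along $\zeta^*$.
For $t\le h$ and $\theta=t/\lambda$ we get
\begin{align*}
d^\psi_R(v,\zeta^*(t))^2&\le(1-\theta)h^2+\theta(\lambda+\Delta)^2-\theta(1-\theta)(\lambda')^2\\
&\le h^2+2t\Delta+t^2+\tfrac1Mh^2+o(h^2).
\end{align*}

\emph{Removing the tilt.}
The last distance is less than $3h$.
So the chains that nearly realize it stay within $4h$ of $y_z$, where $\psi\ge-4\delta h$.
Hence $d_{r+6\delta h}(v,\zeta^*(t))\le d^\psi_R(v,\zeta^*(t))$.
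By \eqref{eq:rail} and Lemma~\ref{lem:radius},
\[d_r(v,\zeta(t))\le d^\psi_R(v,\zeta^*(t))+(1+6P)\delta h.\]
Since $\delta$ can be taken arbitrarily small, the lemma follows.
\end{proof}

\begin{corollary}\label{cor:atoms}
The measure $\nu$ has no negative atoms.
\end{corollary}

\begin{proof}
Let $z=\gamma(t_0)$.
If $\rho(z)=0$, then $\md\rho\circ\gamma$ is differentiable at $t_0$.
Otherwise, apply the lemma to $v_\pm=\gamma(t_0\pm h)$ with $t=\theta h$, where $0<\theta\le1$.
Since $d_r(v_-,v_+)=2h$, we get
\begin{align*}
2h^2&\le d_r(v_-,\zeta(t))^2+d_r(v_+,\zeta(t))^2\\
&\le2h^2+2\theta h(\Delta_-+\Delta_+)+2\theta^2h^2+o(h^2).
\end{align*}
So the jump of $(\rho\circ\gamma)'$ at $t_0$ is at least $-\theta$ for every such $\theta$.
\end{proof}

\parbf{The diffuse part.}
Suppose $\nu$ has a negative part.
We move a short arc of $\gamma$ by the resolvent of a convex function on $Y$, as in \cite{J,M}, and the arc becomes shorter.
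The motion nearly follows geodesics to $p$, so the new arc barely leaves the tube.
This will contradict \eqref{eq:force}.

\begin{proof}[Proof of Theorem~\ref{thm:tube}]
Assume the negative part $\nu^-$ of $\nu$ is nonzero.
By Corollary~\ref{cor:atoms}, it has no atoms.

\emph{Choice of a point.}
Set $m=\mu+|\nu|+dt$ and $e_\Theta=(\rho-\rho^\Theta_r)\circ\gamma\ge0$.
By Lemma~\ref{lem:measure}, $e_\Theta'$ has locally bounded variation.
Let $Z_\Theta$ be the set of zeros of $e_\Theta$ that are not atoms of $e''_\Theta$.
Then $e'_\Theta=0$ on $Z_\Theta$.
The nonatomic part of the derivative of a function of bounded variation vanishes on its level sets \cite[Proposition 3.92]{AFP}.
So $|e''_\Theta|(Z_\Theta)=0$.

By the differentiation theorem for measures, $\nu^-$-almost every point has the properties listed below.
Choose one and shift the parameter so that it is $0$.
Write $z=\gamma(0)$ and $I=(-l,l)$, where $l\to0$.
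\begin{itemize}
\item $\rho(z)>0$ and $m(I)\to0$.
\item $|\nu+c\cdot m|(I)=o(m(I))$ for some $c>0$.
\item For each rational $\Theta\ge\Theta(z)$, we have $0\in Z_\Theta$ and $|e''_\Theta|(I)=o(m(I))$.
\end{itemize}
Since $m\ge dt$, there is a sequence $l\to0$ along which $m(I)\le3\cdot m(\frac12I)$.
All estimates below are taken along this sequence and are uniform in $t\in\bar I$.
Set
\[\sigma=l\cdot m(I)\qquad\text{and}\qquad R=r+20\sigma;\]
so $2l^2\le\sigma=o(l)$.
The third property gives $e_\Theta=o(\sigma)$ on $\bar I$.
Since $\Theta$ may be arbitrarily close to $\Theta(z)$,
\begin{equation}\label{eq:lower}
\rho_R(\gamma(t))+20\sigma\cdot\Theta(z)\ge\rho(\gamma(t))-o(\sigma).
\end{equation}

\emph{A convex function.}
By Lemma~\ref{lem:force}, $y|_{\bar I}$ stays within $\sigma$ of its chord, and the speed of the chord tends to $1$.
Let $N$ be the closed $3\sigma$-neighborhood of the chord; it is convex.
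Set $S=\md'(\rho(z))>0$.
Given $q\in N$, choose $t\in\bar I$ with $|q-y(t)|<5\sigma$ and set
\[g(q)=\tfrac1S\md\rho_R(x(t),q)+20\sigma\cdot\Theta(z).\]
Two choices of $t$ differ by at most $13\sigma$; so $g$ is well-defined by Lemma~\ref{lem:sheets}(a).
Locally $t$ can be kept fixed.
Hence $g$ is $(1+o(1))$-Lipschitz, and by the key lemma $g''\ge\Lambda$ along unit-speed geodesics in $N$, for a constant
\[\Lambda=\tfrac1S(1-\kappa\cdot\md\rho(z))+o(1)>0.\]
Set $k=\frac1S\md\rho\circ\gamma$; then $k''=\frac1S\nu+\Lambda+o(1)$ on $I$.
By \eqref{eq:lower}, \eqref{eq:theta} and Lemma~\ref{lem:sheets}(a),
\begin{equation}\label{eq:g}
g(y(t))\ge k(t)-o(\sigma)\qquad\text{and}\qquad g(y_v)\le\tfrac1S\md\rho(v)+o(\sigma)
\end{equation}
whenever $d_r(\gamma(t),v)\le2\sigma$.

Fix a smooth function $\chi_0\colon\RR\to[0,1]$ that is supported in $(-1,1)$ and equals $1$ on $[-\frac12,\frac12]$.
Fix a small $\eps\in(0,1)$ and set $\chi(t)=\eps\sigma\chi_0(t/l)$.
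Let $\bar y(t)$ be the minimum point in $N$ of the function
\[\Phi_t(q)=\chi(t)g(q)+\tfrac12|q-y(t)|^2.\]
Then $\bar y(\pm l)=y(\pm l)$, and by strong convexity
\begin{equation}\label{eq:resolvent}
\Phi_t(q)\ge\Phi_t(\bar y(t))+\tfrac12(1+\Lambda\chi(t))\cdot|q-\bar y(t)|^2.
\end{equation}

\emph{The new curve is not much shorter.}
Consider the lens
\[L_t=\{v:d_r(\gamma(t),v)\le\chi(t)+\sigma^2,\ \rho(v)\le\rho(\gamma(t))-\chi(t)+\sigma^2\}.\]
The point at distance $\chi(t)$ from $\gamma(t)$ on a geodesic to $p$ lies in $L_{t'}$ for all $t'$ close to $t$, uniformly in $t$.
For $v\in L_t$, the inequalities \eqref{eq:g} and the Lipschitz bound on $g$ give
\[g(y_v)=k(t)-\chi(t)+o(\sigma)=g(y(t))-\chi(t)+o(\sigma).\]
Therefore
\[\Phi_t(y_v)\le\chi(t)g(y(t))-\tfrac12\chi(t)^2+o(\sigma^2)\le\min\Phi_t+o(\sigma^2),\]
where the second inequality uses the Lipschitz bound again.
By \eqref{eq:resolvent}, there is $h=o(\sigma)$ such that $|y_v-\bar y(t)|\le h$ for all $t\in\bar I$ and $v\in L_t$.
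In particular,
\begin{equation}\label{eq:value}
g\circ\bar y=k-\chi+o(\sigma).
\end{equation}

By Lemma~\ref{lem:lens}, the points $(x_v,\bar y(t))$ with $v\in L_t$ are mutually equivalent in $T_{r+h}$.
For a fine partition of $\bar I$, consecutive lenses intersect; also $\gamma(\pm l)\in L_{\pm l}$.
So the polygon inscribed in $\bar y$ lifts to a chain from $\gamma(-l)$ to $\gamma(l)$ in $T_{r+h}$.
By \eqref{eq:force},
\begin{equation}\label{eq:long}
\length\bar y\ge2l-h\cdot\mu(I)=2l-o(\sigma^2/l).
\end{equation}

\emph{The new curve is shorter.}
Write $y_i,\bar y_i,\chi_i$ for the values at $t_i$.
Add \eqref{eq:resolvent} for $(t_1,\bar y_2)$ and for $(t_2,\bar y_1)$, and use the $\CAT(0)$ inequality
\[|y_1-\bar y_2|^2+|y_2-\bar y_1|^2\le|y_1-y_2|^2+|\bar y_1-\bar y_2|^2+|y_1-\bar y_1|^2+|y_2-\bar y_2|^2.\]
We obtain
\[(1+\Lambda\chi_1+\Lambda\chi_2)|\bar y_1-\bar y_2|^2\le(t_1-t_2)^2-2(\chi_1-\chi_2)(g(\bar y_1)-g(\bar y_2)).\]
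Hence $\bar y$ is Lipschitz, and $(1+2\Lambda\chi)|\bar y'|^2\le1-2\chi'\cdot(g\circ\bar y)'$ almost everywhere.
It follows that
\[|\bar y'|\le\tfrac12\Bigl((1+2\Lambda\chi)|\bar y'|^2+\frac1{1+2\Lambda\chi}\Bigr)\le1-\chi'\cdot(g\circ\bar y)'-\Lambda\chi+O(\sigma^2).\]
Integrate by parts and use \eqref{eq:value}.
Since $\int|\chi''|=O(\sigma/l)$ and $\int\chi=O(\sigma l)=O(\sigma^2/l)$, we get
\begin{align*}
\length\bar y-2l&\le\int\chi''\cdot(k-\chi)\,dt-\Lambda\int\chi\,dt+o(\sigma^2/l)\\
&=\frac1S\int\chi\,d\nu+\int(\chi')^2\,dt+o(\sigma^2/l)\\
&\le\Bigl(-\frac{c\eps}{3S}+\eps^2\int(\chi_0')^2\,dt+o(1)\Bigr)\cdot\frac{\sigma^2}l.
\end{align*}
For small $\eps$ this contradicts \eqref{eq:long}.
\end{proof}

\section{Proof assembling}\label{sec:proof}

\begin{proof}[Proof of the main theorem]
By Lemma~\ref{lem:intrinsic}, it suffices to show that each geodesic triangle of perimeter less than $2\varpi$ in $\intr E_f$ is thin.
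By the majorization theorem, its image in $Y$ lies in a closed ball $B$ of radius less than $\varpi/2$.
By the restriction principle, we may replace $Y$ by $B$, and $E$ by the component of $f^{-1}(B)$ that contains the triangle.
The map remains saddle, and now $E$ is a continuum.

\emph{Case $\kappa\le0$.}
By Lemma~\ref{lem:zero}(c) and the restriction principle, we may also assume that $\intr E_f$ has finite diameter.
By Theorem~\ref{thm:tube}, $d_r$ satisfies the $\CAT(\kappa)$ four-point condition for each $r>0$.
By Lemma~\ref{lem:zero}(b), the restriction of $d_r$ to $E$ converges to the intrinsic pseudometric as $r\to0$.
Since $\intr E_f$ is complete and geodesic, it is $\CAT(\kappa)$ \cite[II.3.9]{BH}.

\emph{Case $\kappa>0$.}
Rescale so that $\kappa=1$.
By Berestovskii's theorem \cite[II.3.14]{BH}, a space is $\CAT(1)$ if and only if its Euclidean cone is $\CAT(0)$.
Let $\hat Y$ be the Euclidean cone over $Y$, let $\hat E=E\times[0,1]/E\times\{0\}$, and define
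\[\hat f\colon\hat E\to\hat Y,\qquad\hat f(x,\tau)=\tau\cdot f(x).\]

Let us show that $\hat f$ is saddle.
It suffices to consider a closed convex set $C$ in the closed unit ball around the tip.
If $C$ contains the tip, then $\hat f^{-1}(C)$ is contractible.
Otherwise, the radial projection $C'\subset Y$ of $C$ is a small convex set.
The projection $\hat f^{-1}(C)\to f^{-1}(C')$ is a surjection of compact spaces whose fibers are intervals.
By the Vietoris--Begle theorem \cite[Section 6.9]{Sp}, it induces an isomorphism in \v Cech cohomology.
So $\HH^1(\hat f^{-1}(C))=0$.

By the first case, $\intr{\hat E}_{\hat f}$ is $\CAT(0)$.
Away from the tip, a curve in $|\hat E|_{\hat f}$ consists of a curve $\gamma$ in $|E|_f$ and a continuous function $\tau$.
By Lemma~\ref{lem:intrinsic}(a), its length can be measured in $\hat Y$.
So for Lipschitz curves it equals
\[\int\sqrt{(\tau')^2+\tau^2\cdot|(f\circ\gamma)'|^2}\,dt.\]
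The same formula gives lengths in the Euclidean cone over $\intr E_f$, and in both spaces the distance to the tip is $\tau$.
Hence $\intr{\hat E}_{\hat f}$ is the closed unit ball in this cone.
By scaling, the whole cone is $\CAT(0)$, and so $\intr E_f$ is $\CAT(1)$.
\end{proof}

\section{Discs}\label{sec:discs}

We recall two definitions from \cite{PS}.
A space $W$ with a closed curve $\delta$ is a \emph{disc-retract} if the mapping cylinder $W_\delta$ is homeomorphic to $\DD$.
A map $s\colon\DD\to Y$ with rectifiable boundary curve is \emph{metric-minimizing} if, for any $s'$ with the same boundary values, every short map $\len\DD_s\to\len\DD_{s'}$ that respects the boundary curves preserves distances.
Here $\len\DD_s$ is the metric space of the length pseudometric $\len{{*}-{*}}_s$.

Set $W=|\DD|_s$, and let $s=\bar s\circ\bar\pi$ be the factorization through $W$.
The projection $\bar\pi$ is continuous \cite[Lemma 2.1]{PS}, so $W$ is a Peano continuum.
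By Lemma~\ref{lem:intrinsic}(a), $\len W_{\bar s}=\intr\DD_s$.

We need a theorem of Lytchak and Petrunin \cite[Theorem 1.1]{LP}, in the form used in \cite[Lemma 4.4]{LW}:
\emph{for each small convex set $C\neq\emptyset$ there is a short retraction $\Psi\colon Y\to C$ that strictly shortens every nonconstant rectifiable curve in $Y\setminus C$.}

\begin{lemma}\label{lem:hat}
Suppose $s$ violates condition (a) of Corollary~\ref{cor:discs}.
Then there is a continuous map $g\colon W\to Y$ that agrees with $\bar s$ on $\bar\pi(\partial\DD)$ and satisfies $\len{{*}-{*}}_g\le\len{{*}-{*}}_{\bar s}$, with strict inequality for some pair of points.
\end{lemma}

\begin{proof}
Take a component of $\DD\setminus s^{-1}(C)$ that misses $\partial\DD$.
It is a union of fibers of $\bar\pi$.
So its image $\Omega\subset W$ is open and misses $\bar\pi(\partial\DD)$; also $\bar s(\partial\Omega)\subset C$.

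Suppose $\Omega$ contains a nonconstant rectifiable curve.
Then it contains a nonconstant geodesic of $\len W_{\bar s}$.
Set $g=\Psi\circ\bar s$ on $\Omega$ and $g=\bar s$ elsewhere.
This change lengthens no curve and shortens the geodesic.

Otherwise, each rectifiable curve that meets $\Omega$ is constant, so no continuous change of $\bar s$ within $\Omega$ can increase lengths.
Contracting along geodesics near a point of $\Omega$, we obtain a map $g$ that is constant on a nonempty open subset of $\Omega$.
This subset contains an arc, and the distance between its ends drops from $\infty$ to $0$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:discs}]
Suppose (a) fails, and let $g$ be as in the lemma.
The map $s'=g\circ\bar\pi$ has the same boundary values as $s$.
By Lemma~\ref{lem:intrinsic}(a), $\intr{x-x'}_{s'}\le\len{\bar\pi(x)-\bar\pi(x')}_g$; so (b) fails.

If $s$ were metric-minimizing, then $W$ would be a disc-retract with boundary curve $\delta=\bar\pi|_{\partial\DD}$, and $\len\DD_s=\len W_{\bar s}$ \cite[Proposition 3.1]{PS}.
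Let $s''$ be the composition of $g$ with the projection $\DD\cong W_\delta\to W$.
Then $\len\DD_{s''}=\len W_g$, and the short map $\len W_{\bar s}\to\len W_g$ does not preserve distances.
So (c) fails as well.

Thus (a) holds in all cases.
By Alexander duality, it means that $s$ is saddle.
By the main theorem, $\intr\DD_s$ is $\CAT(\kappa)$.

Condition (a) for one-point sets says that $s$ has no bubbles.
By \cite[Lemma 3.3]{PS}, $W$ is then a disc-retract with boundary curve $\delta$.
If $\length\delta<2\varpi$, the majorization theorem provides a continuous disc in $\intr\DD_s$ that spans $\delta$.
Together with the cylinder, it defines a map $\DD\to W_\delta$ that is a homeomorphism on the boundary and hence is onto.
So this disc covers $W$.
It follows that $\intr\DD_s$ is compact, and the continuous bijection $\intr\DD_s\to W$ is a homeomorphism.
\end{proof}

\end{document}
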